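\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\sH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dis}{\mathfrak{d}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
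\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{hypo}{Hypothesis}
\numberwithin{equation}{section}

\title{Central limit theorem for the minimal cutsets in high-dimensional isotropic first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract:} We study first passage percolation on $\sR^d$ with capacities given by a local, smooth and isotropic function of a Poisson process. Let $\tau_n$ be the least capacity of a surface that spans the boundary of a $(d-1)$-dimensional cube of side $n$. For $d\geq 6$ and for any strength of the disorder, we prove that $(\tau_n-\E\tau_n)/n^{(d-1)/2}$ converges to a Gaussian law. To do so, we show that the minimizing surface converges to an infinite minimal surface whose height has finite moments of all orders, and that a stationary minimal surface is determined by the environment and by its mean height. We also deduce that the volume order upper large deviations of the maximal flow have an at least quadratic cost.

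\section{Introduction}
\subsection{First definitions and main results}
\subsubsection{The environment, cutsets and minimal sets}

Let $d\geq6$ and $D=d-1$. We write $x=(\bar x,z)\in\sR^D\times\sR$, we identify $y\in\sR^D$ with $(y,0)$, and we set $\sH=\{z<0\}$. Open balls are denoted by $B(x,r)$ in $\sR^d$ and by $B'(y,r)$ in $\sR^D$. The Lebesgue measure is $|\cdot|$ and the $D$-dimensional Hausdorff measure is $\cH$.

Let $\omega$ be a Poisson process of intensity $\lambda>0$ on $\sR^d$. The capacity at the point $x$ is $t(x)=F(\omega-x)$, where $F$ is a function on point configurations.

\begin{hypo}\label{hypo:F} There exists $M<\infty$ such that
\begin{enumerate}[(i)]
\item $1\leq F\leq M$, and $F(\omega)$ depends only on $\omega\cap B(0,1)$;
\item $F$ is invariant under the orthogonal group;
\item for each $k$, the map $(p_1,\dots,p_k)\mapsto F(\{p_1,\dots,p_k\})$ is smooth, and the first two derivatives of $u\mapsto F(\{p_i+uv_i:i\leq k\})$ are bounded by $Mk$ whenever all $|v_i|\leq1$.
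\end{enumerate}
\end{hypo}

Hypothesis \ref{hypo:F} is assumed everywhere. The next one only serves to exclude a degenerate limit.

\begin{hypo}\label{hypo:mono}
For every $\omega$, the function $p\mapsto F(\omega)-F(\omega\cup\{p\})$ is nonnegative and not identically zero.
\end{hypo}

For instance, let $\kappa\geq0$ be a nonzero smooth radial function supported in $B(0,1)$. Then
\[t(x)=1+\beta\exp\Big(-\sum_{p\in\omega}\kappa(p-x)\Big)\]
satisfies both hypotheses for every $\beta>0$. To check (iii), use $|\nabla\kappa|^2\leq C\kappa$ and the Cauchy--Schwarz inequality.

\step{Cutsets.} The capacity of a surface $S$ is $T(S)=\int_St\,d\cH$. Let $\Sigma$ be a hypersquare, that is, a $D$-dimensional cube in $\sR^d$, and let $\partial\Sigma$ be its relative boundary. A cutset of $\Sigma$ is a symmetric difference $\partial^*U\sd\Sigma$, where $\partial^*U$ is the reduced boundary of a set $U$ of finite volume and finite perimeter. These are the surfaces whose boundary modulo $2$ is $\partial\Sigma$. They may have overhangs and handles. We set
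\[\tau(\Sigma)=\min\{T(S):S\text{ is a cutset of }\Sigma\},\qquad Q=Q_n=[0,n]^D,\qquad \tau_n=\tau(Q_n).\]
In the plane this definition gives the passage time between two points. In general it is the continuous version of the anchored flow $\tau(A,h)$ of \cite{RT,DT}, without the walls of the cylinder. We fix a measurable choice of a minimizer $S_n=\partial^*U_n\sd Q_n$ and put $A_n=\sH\sd U_n$. Above $Q_n$, the surface $S_n$ is the boundary of $A_n$.

Since $\E\tau_{kn}\leq k^D\E\tau_n$ for integer $k$, and $|\tau_n-\tau_{n'}|\leq M|n^D-n'^D|$, the flow constant $\nu=\lim\E\tau_n/n^D$ exists. It belongs to $[1,M]$.

\step{Minimal sets.} A set $A$ is minimal in an open set $O$ if no modification of $A$ in a compact subset of $O$ lowers the capacity of $\partial^*A$. When $O=\sR^d$ we simply say that $A$ is minimal. The height of $A$ above $y\in\sR^D$ is
\[H_A(y)=\inf\big\{r\geq0:\ A\text{ and }\sH\text{ coincide a.e. in }B'(y,1)\times\{|z|>r\}\big\}.\]

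\subsubsection{The limiting surface and main results}

Our main result identifies the fluctuations of $\tau_n$.

\begin{thm}[Central limit theorem]\label{thm:clt}
Let $d\geq6$. There exists $\sigma\in[0,+\infty[$ such that, as the integer $n$ goes to infinity,
\[\frac{\Var\tau_n}{n^{d-1}}\longrightarrow\sigma^2\qquad\text{and}\qquad\frac{\tau_n-\E\tau_n}{n^{(d-1)/2}}\longrightarrow\mathcal N(0,\sigma^2)\quad\text{in law.}\]
Under hypothesis \ref{hypo:mono}, we have $\sigma>0$.
\end{thm}

It comes from a description of the surface itself. A \emph{stationary pair} is a coupling $(\omega,A)$ of the Poisson process with a set of locally finite perimeter, whose law is invariant under the translations of $\sR^D$, and such that $\E H_A(0)<\infty$. By the ergodic theorem, it has a mean height
\[m(A)=\lim_{r\to\infty}r^{-D}\int_{Q_r\times\sR}(\ind_A-\ind_\sH)\,dx.\]
The pair is called minimal if $A$ is almost surely minimal.

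\begin{thm}[The infinite minimal surface]\label{thm:surface}
Let $d\geq6$. There exists a measurable map $\omega\mapsto\cA(\omega)$ with the following properties.
\begin{enumerate}[(i)]
\item $(\omega,\cA(\omega))$ is a minimal stationary pair, $m(\cA)=0$, and $\E H_\cA(0)^q<\infty$ for all $q\geq1$.
\item Set $\cA_m(\omega)=\cA(\omega-me_d)+me_d$. For any minimal stationary pair $(\omega,A)$, the variable $m(A)$ is independent of $\omega$, and $A=\cA_{m(A)}(\omega)$ almost surely.
\item $\E\,|(A_n\sd\cA)\cap(Q_n\times\sR)|=o(n^{d-1})$.
\end{enumerate}
\end{thm}

Let $\Phi_n$ be the maximal flow from the bottom to the top of $[0,n]^d$. We define it in its dual form, as the least capacity of $\partial^*A\cap(]0,n[^D\times\sR)$ among the sets $A$ with $\sH\subset A\subset\{z<n\}$.

\begin{thm}[Upper large deviations]\label{thm:uld}
Let $d\geq6$. There exists $c>0$ such that
\[\forall\ep>0\qquad\limsup_{n\to\infty}\frac1{n^d}\log\Prb\big(\Phi_n\geq(\nu+\ep)n^{d-1}\big)\leq-c\,\ep^2.\]
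\end{thm}

All three theorems rest on the following estimate. Its constant must be independent of $n$: even a logarithmic loss would leave us without a limiting surface.

\begin{thm}\label{thm:height}
Let $d\geq6$. For each $q\geq1$ there exists $C_q$ such that, for all $n\geq1$,
\[\E\int_{S_n}\dist(x,Q_n)^q\,d\cH(x)\leq C_q\,n^{d-1}.\]
\end{thm}

\begin{rk}
No smallness is required of the disorder. However, we use in an essential way the isotropy, the invariance of $\omega$ under volume preserving maps, and the strong maximum principle. The corresponding statements for i.i.d. capacities on $\mathbb Z^d$ are not proved here.
\end{rk}

\subsection{Background}\label{sect:tools}

The constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $d,\lambda,M$ and on the exponents of the moments under consideration, unless stated otherwise. For two matrices we write $E:E'=\sum E_{ij}E'_{ij}$. We will use the following known results.

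\subsubsection{Tools from geometric measure theory}
General references are \cite{Maggi,SimonGMT}. The functional $T$ is the area for the smooth metric $t^{2/D}dx^2$. A set $A$ minimal in $O$ can thus be taken open, with $\partial A=\overline{\partial^*A}$ in $O$, and $\partial A$ is a smooth hypersurface outside a closed $\cH$-null set. We denote its normal by $\nn$.

\begin{itemize}
\item[(G1)] \emph{Density.} If $x\in\partial A$ and $B(x,r)\subset O$, then $A$ and its complement both have volume at least $cr^d$ in $B(x,r)$, and $cr^D\leq\cH(\partial A\cap B(x,r))\leq Cr^D$. The constants depend only on $d$ and $M$. For sets with these bounds, $L^1_{loc}$ convergence implies local Hausdorff convergence of the boundaries.
\item[(G2)] \emph{Closure.} If $t_j\to t$ locally uniformly, $A_j$ is minimal for $t_j$ and $A_j\to A$ in $L^1_{loc}$, then $A$ is minimal for $t$. Moreover $\int_{\partial A_j}G(x,\nn)\,d\cH\to\int_{\partial A}G(x,\nn)\,d\cH$ for every continuous compactly supported $G$.
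\item[(G3)] \emph{De Giorgi's theorem.} Suppose that $A$ minimizes the Euclidean perimeter in $B(0,1)$, that $0\in\partial A$ and that $\partial A\cap B(0,1)\subset\{|z|\leq\theta\}$. For small $\theta$, the set $\partial A\cap B(0,1/2)$ lies on a graph over $\sR^D$ whose Lipschitz constant goes to $0$ with $\theta$.
\item[(G4)] \emph{Mean value inequality} \cite[\S17]{SimonGMT}. Let $v\geq0$ be convex on $\sR^d$. Suppose that, in a neighborhood of the support of $v$, the closed set $S$ is locally the boundary of a Euclidean perimeter minimizer. Then $v(x)\leq Cr^{-D}\int_{S\cap B(x,r)}v\,d\cH$ for all $x\in S$ and $r>0$.
\item[(G5)] \emph{Strong maximum principle} \cite{Simon}. If $A\subset A'$ are minimal and have connected boundaries, then these boundaries are equal or disjoint.
\end{itemize}

\subsubsection{Tools from probability}
\begin{itemize}
\item[(P1)] \emph{Talagrand's inequality} \cite{Talagrand}. Let $f$ be a function of finitely many independent variables $\xi_i$. Suppose that for each $\xi$ there are $\alpha_i(\xi)\geq0$ such that $\sum\alpha_i(\xi)^2\leq v$ and $f(\xi')\leq f(\xi)+\sum\alpha_i(\xi)\ind_{\xi_i\neq\xi'_i}$ for all $\xi'$. Then $f$ differs from its median by at least $a$ with probability at most $4e^{-a^2/4v}$.
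\item[(P2)] \emph{Mecke's formula.} For $f\geq0$, we have $\E\sum_{p\in\omega}f(p,\omega)=\lambda\int\E f(p,\omega\cup\{p\})\,dp$.
\item[(P3)] \emph{Martingale representation} \cite{LP}. For a square integrable field $\Gamma(p)=\Gamma(p,\omega)$, let
\[\mathcal I(\Gamma)=\int\E\big[\Gamma(p)\mid\omega\cap\{x_1<p_1\}\big]\,(\omega(dp)-\lambda\,dp).\]
If $f$ is square integrable and depends on a bounded region, then $f-\E f=\mathcal I(\Gamma)$ with $\Gamma(p)=f(\omega\cup\{p\})-f(\omega)$. By the It\^o isometry,
\begin{equation}\label{eq:ito}
\lambda\int(\E\Gamma(p))^2dp\leq\E\,\mathcal I(\Gamma)^2\leq\lambda\int\E\,\Gamma(p)^2dp.
\end{equation}
\end{itemize}

\subsection{State of the art}

\subsubsection{Laws of large numbers and large deviations}
Kesten \cite{Kesten} proposed surfaces of minimal weight as a higher-dimensional form of first passage percolation. On the lattice, Rossignol and Th\'eret \cite{RT} obtained the flow constant in every direction. Dembin and Th\'eret \cite{DT} proved a large deviation principle of speed $n^d$ for the streams and the maximal flow. Their rate function is positive above the typical value, and its order of growth there is not determined. The present work started from that question and from the question of the typical fluctuations.

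\subsubsection{Fluctuations and localization}
The physics literature \cite{HH,Fisher} predicts that domain walls are flat when their dimension $D$ exceeds $4$. Dembin and Garban \cite{DG} proved, for two-valued capacities, that the flow from top to bottom has variance $O(n^{d-1}/\log n)$. For anchored surfaces in high dimension they expect localization and a variance of order $n^{d-1}$. Bassan, Gilboa and Peled \cite{BGP} proved localization and convergence of the horizontal minimal cutset on $\mathbb Z^d$, $d\geq4$, when the capacities are sufficiently concentrated.

Dembin, Elboim, Hadas and Peled \cite{DEHP} treated any strength of the disorder in the harmonic model, where the surface is a graph and its area is replaced by the Dirichlet energy. They proved localization for $D\geq5$ and delocalization for $D\leq4$. This is the closest earlier work, and theorem \ref{thm:height} is a counterpart of their localization theorem for true minimal surfaces. We know of no earlier limit law for the capacity of a minimal cutset in dimension $d\geq3$.

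\subsubsection{Continuous media}
Isotropic models of passage times go back at least to Howard and Newman \cite{HN}. Environments like ours are studied in \cite{BSS,AB}. The homogenization of random surface energies is established in \cite{CDSZ}, and upper bounds on their fluctuations appear in \cite{BR}. In periodic media, Moser \cite{Moser} and Caffarelli and de la Llave \cite{CL} constructed ordered families of minimizers at bounded distance from hyperplanes. Theorem \ref{thm:surface} provides such a family in a random medium.

\subsection{Sketch of the proof}

\subsubsection{Sketch of the proof of theorem \ref{thm:height}}
Move the surface and the Poisson points together along a divergence free field supported at scale $s$. The law of the environment is preserved, so the minimal capacity changes by $O(s^{D/2})$. This forces the first variation to be $O(s^{3D/4})$ for a field of unit gradient. The comparison with a displaced environment, and its summation over dyadic scales, come from \cite{DEHP}.

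In the harmonic model the first variation is exactly the Laplacian of the height. Here it is the integral of a random stress, whose average we know only up to an error $o(1)$. That error is much larger than the slopes we want to detect. Isotropy makes the stress symmetric, so the error only multiplies the symmetric part of the gradient of the field. We therefore use fields that bend the medium, as in the Kirchhoff--Love theory of plates. Their symmetric gradient is proportional to the height. The error is then a small multiple of the quantity to be bounded, and the Calder\'on--Zygmund inequality lets us absorb it with no logarithmic loss. What is left is the dyadic sum $\sum s^{1-D/4}$, which is finite for $d\geq6$.

\subsubsection{Sketch of the proof of theorems \ref{thm:surface} and \ref{thm:clt}}
A height bound does not imply Gaussian fluctuations. If two flat surfaces were competing, $\tau_n$ would behave like the minimum of two Gaussian variables. We exclude this in two steps. As in Moser's theory, the strong maximum principle prevents stationary minimal surfaces from crossing, so they are indexed by their mean height. A second use of the bending fields shows that $S_n$ selects the mean height $0$. The cost of adding a Poisson point is then almost a local function of $\omega$. We conclude by the stabilization method of Kesten and Lee \cite{KL} and Penrose and Yukich \cite{PY}.

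\subsubsection{Organization of the paper}
Section \ref{sect:prop} collects a priori bounds. Section \ref{sect:tech} introduces the stress and the qualitative homogenization that we need. Theorems \ref{thm:height} and \ref{thm:surface} are proved in sections \ref{sect:height} and \ref{sect:surface}, and theorems \ref{thm:clt} and \ref{thm:uld} in section \ref{sect:clt}.

\section{Properties of the minimal cutsets}\label{sect:prop}

We write $S$ for the closed support of $\cH|_{S_n}$, and we set
\[\dis(x)=\dist(x,Q),\qquad N(x)=1+\card(\omega\cap B(x,2)),\qquad d\mu=N\,d\cH|_S,\]
\[h_s(y)=\sup\{\dis(x):x\in S\cap B(y,s)\}\qquad(y\in\sR^D,\ \sup\emptyset=0).\]
We state three lemmas and then prove them.

\begin{lem}\label{lem:density}
The minimum defining $\tau_n$ is attained. In any ball that misses $\partial Q$, the set $S$ is the boundary of a set minimal in that ball. Moreover $\cH(S\cap B(x,r))\leq Cr^D$ for all $x$ and $r$, and $S\subset B(0,C_0n)$ for a constant $C_0\geq d$.
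\end{lem}

\begin{lem}\label{lem:zeta}
For $s\geq1$ and $y\in\sR^D$ there is a variable $\zeta_s(y)\geq1$, depending only on $\omega$, such that $\mu(B(y,10s))\leq s^D\zeta_s(y)$ and $\Prb(\zeta_s(y)>Ca)\leq e^{-as}$ for $a\geq1$. In particular, for any event $\mathcal E$ and any $p\geq1$,
\begin{equation}\label{eq:zeta}
\E[\zeta_s(y)^p\ind_{\mathcal E}]\lesssim\Prb(\mathcal E)+e^{-s}.
\end{equation}
The bound on $\mu$ also holds when $S$ is replaced by the boundary of any minimal set.
\end{lem}

\begin{lem}\label{lem:conc}
Let $W$ be the union of the unit lattice cubes that meet a ball of radius $r\geq1$. Conditionally on $\omega\setminus W$, the variable $\tau_n$ differs from its conditional median by at least $a$ with probability at most $4\exp(-ca^2/r^D)$. The same holds without conditioning, with $r=n$.
\end{lem}

\begin{proof}[Proof of lemma \ref{lem:density}]
If a ball misses $\partial Q$, its intersection with $\{z=0\}$ lies inside $Q$ or outside $Q$. In this ball, $\partial^*U\sd Q$ is accordingly the reduced boundary of $\sH\sd U$ or of $U$. As $\cH(\partial Q)=0$, the capacity is lower semi-continuous in $U$ for the $L^1_{loc}$ topology. A minimizing sequence has bounded perimeter, hence bounded volume, so a minimizer exists. Its local minimality follows from the same description.

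Replacing $U_n$ by $U_n\setminus B(x,r)$ removes $S\cap B(x,r)$ and adds at most $\partial B(x,r)\cup(Q\cap B(x,r))$. This gives the upper bound. Finally, (G1) yields $c\dist(x,\partial Q)^D\leq\cH(S)\leq Mn^D$ for $x\in S$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:zeta}]
For $1\leq r\leq s$, the set $S\cap B(y,10s)$ meets $O((s/r)^D)$ dyadic cubes of side $r$. This follows from the density bounds for the cubes at distance at least $r$ from $\partial Q$, and the other cubes number $O((s/r)^{D-1})$. Ordered by inclusion, all these cubes form a forest with $O(1)$ roots, bounded degrees and $O(s^D)$ vertices. There are at most $e^{Cs^D}$ such forests. For each of them, the number of points of $\omega$ within distance $2$ of its unit cubes is a Poisson variable of mean $O(s^D)$. Let $N^*$ be the largest of these numbers. Then $\mu(B(y,10s))\leq C(s^D+N^*)$. We take $\zeta_s(y)=C(1+N^*/s^D)$ and apply a union bound.
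\end{proof}

\begin{proof}[Proof of lemma \ref{lem:conc}]
Use $S_n(\omega)$ as a competitor in another environment. This gives the assumption of (P1), where $\alpha_i$ is $M$ times the area of $S$ within distance $1$ of the $i$-th cube. By lemma \ref{lem:density}, $\sum\alpha_i^2\lesssim r^D$, and $\tau_n$ depends only on $\omega\cap B(0,C_0n+1)$.
\end{proof}

\section{Technical lemmas}\label{sect:tech}
\subsection{The stress}

For $p\in\omega$, let $f_p(x)$ be the gradient of $t(x)$ with respect to $p$. It vanishes if $|p-x|\geq1$, and $\sum_p|f_p(x)|\leq MN(x)$. For a vector field $X$ and a regular point $x$ of the surface, we define
\begin{align*}
\cD_X(x)&=t(x)(I-\nn\otimes\nn):\nabla X(x)+\sum_{p\in\omega}f_p(x)\cdot(X(p)-X(x)),\\
\Theta(x)&=t(x)(I-\nn\otimes\nn)+\sum_{p\in\omega}f_p(x)\otimes(p-x).
\end{align*}
We call $\Theta$ the stress. We denote by $P=I-e_d\otimes e_d$ the horizontal projection.

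\begin{lem}\label{lem:stress}
The matrix $\Theta$ is symmetric, $|\Theta|\lesssim N$, and
\begin{equation}\label{eq:DX}
|\cD_X(x)|\lesssim N(x)\sup_{B(x,2)}|\nabla X|,\qquad|\cD_X(x)-\Theta(x):\nabla X(x)|\lesssim N(x)\sup_{B(x,2)}|\nabla^2X|.
\end{equation}
Suppose that $|\nabla X|\lesssim1$, and that $X$ is linear or satisfies $\|X\|_\infty\|\nabla^2X\|_\infty\lesssim1$. Let $\pi_u$ be its flow and $J_u$ the Jacobian of $\pi_u$ along the surface. For $|u|$ smaller than a constant $u_0$, the value $F(\pi_u\omega-\pi_ux)$ depends only on $\omega\cap B(x,2)$, and
\begin{equation}\label{eq:deform}
F(\pi_u\omega-\pi_ux)\,J_u(x)=t(x)+u\,\cD_X(x)+O(u^2N(x)).
\end{equation}
\end{lem}

\begin{proof}
If $E$ is antisymmetric, $F(e^{uE}(\omega-x))$ does not depend on $u$. Hence $\sum_pf_p\cdot E(p-x)=0$, which is the symmetry of $\Theta$. Taylor's formula gives \eqref{eq:DX}.

We have $\nabla\pi_u=I+u\nabla X+O(u^2)$. Thus $\pi_u^{-1}$ is $2$-Lipschitz for small $u$, and $J_u=1+u(I-\nn\otimes\nn):\nabla X+O(u^2)$. For $p\in B(x,2)$ we get $\pi_up-\pi_ux=p-x+u(X(p)-X(x))+O(u^2)$. Now \eqref{eq:deform} follows from hypothesis \ref{hypo:F}(iii).
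\end{proof}

\subsection{Large scale limits}

The first two steps of the next proof are the usual blow-up argument of homogenization, see for instance \cite{CDSZ}.

\begin{lem}\label{lem:blowup}
For $j\geq1$, $y\in\sR^D$ and $\rho\geq1$, there is an event $\cG_j(y,\rho)$ of probability at least $1-C_je^{-c_j\rho}$ with the following property. Let $\rho_j\to\infty$ and $\omega_j\in\cG_j(y_j,\rho_j)$. In the environment $\omega_j$, take either a surface $S_{n_j}$ or the boundary of a minimal set, and let $S^j$ be its image by $x\mapsto(x-y_j)/\rho_j$. Let $B$ be a ball that misses the images of the sets $\partial Q_{n_j}$.

Then a subsequence of $(S^j)$ converges in $B$, in the local Hausdorff sense, to the boundary $S^\infty$ of a Euclidean perimeter minimizer. With $t$ and $\Theta$ transported to $S^j$, we have weakly in $B$
\[t\,\cH|_{S^j}\rightharpoonup\nu\,\cH|_{S^\infty},\qquad(\Theta:E)\,\cH|_{S^j}\rightharpoonup\nu\,\big((I-\nn\otimes\nn):E\big)\,\cH|_{S^\infty}\]
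for every symmetric matrix $E$ of trace zero.
\end{lem}

\begin{proof}
Let $(\Sigma_i)$ be a dense sequence of hypersquares. Enumerate as $(G_k)$ the matrices $e^{uE}$, where $u$ is rational and $E$ runs over a basis of the symmetric matrices of trace zero. The process $G_k(\omega-y)$ has the law of $\omega$. Let $\tau^k$ be the associated minimal capacity. We define $\cG_j(y,\rho)$ by
\[\forall i,k\leq j\qquad|\rho^{-D}\tau^k(\rho\Sigma_i)-\nu\cH(\Sigma_i)|\leq1/j\quad\text{and}\quad\zeta_{i\rho}(y)\leq C.\]
Its probability is controlled by lemmas \ref{lem:zeta} and \ref{lem:conc}. Moving a hypersquare changes $\tau$ by at most $M$ times the area swept by its boundary. Hence, along our sequence, the rescaled value of $\tau^k(\Sigma)$ converges to $\nu\cH(\Sigma)$ for every $\Sigma$ and $k$.

Write $S^j=\partial A^j$ in $B$. By (G1) and after extraction, $A^j\to A$ in $L^1_{loc}$, $S^j\to S^\infty=\partial A$, and $t\cH|_{S^j}$ converges weakly to a measure $\gamma$.

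\step{Step 1. Lower bound.} Let $x\in\partial^*A$ and $\delta>0$. Let $K$ be a cube of side $r$ centered at $x$, whose middle section $\Sigma$ is tangent to $\partial^*A$. For small $r$ and then large $j$, the set $A^j$ agrees in $K$ with the tangent half-space $\sH'$, except within distance $\delta r$ of $\Sigma$. The set $U=(A^j\sd\sH')\cap K$ defines a cutset of $\Sigma$ of capacity at most $T(S^j\cap K)+C\delta r^D$. Therefore $\gamma(\overline K)\geq(\nu-C\delta)r^D$. By differentiation of measures, $\gamma\geq\nu\cH|_{S^\infty}$.

\step{Step 2. Upper bound.} Let $B_1\Subset B$ be a ball with $\gamma(\partial B_1)=0$, and let $A'\sd A\Subset B_1$. Choose a polyhedral set whose perimeter in $B_1$ and whose trace on $\partial B_1$ are within $\delta$ of those of $A'$. Cover its boundary in $B_1$, up to an area $\delta$, by finitely many disjoint hypersquares contained in its faces. Replace $A^j$ by this set in $B_1$, and then replace each hypersquare by its minimal cutset, adding surfaces modulo $2$. The result is a competitor for $S^j$. Letting $j\to\infty$ and $\delta\to0$, we obtain
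\[\gamma(B_1)\leq\nu\,\cH(\partial^*A'\cap B_1).\]
With step 1, this shows that $A$ minimizes the perimeter. The choice $A'=A$ gives $\gamma=\nu\cH|_{S^\infty}$.

\step{Step 3. The stress.} Let $E$ belong to the basis. By the bound on $\zeta$, the measures $(\Theta:E)\cH|_{S^j}$ are locally bounded. Let $\gamma_E$ be a weak limit, and let $\chi\geq0$ be continuous with compact support in $B$. Step 1 did not use minimality, so it applies to the sets $e^{uE}A^j$ in the environments $e^{uE}(\omega_j-y_j)$. With \eqref{eq:deform}, it gives for small rational $u$
\[\nu\int_{S^\infty}\chi J_u\,d\cH\leq\int\chi\,d\gamma+u\int\chi\,d\gamma_E+C_\chi u^2.\]
The two sides agree at $u=0$ by step 2. Since $u$ takes both signs, their first order terms agree too.
\end{proof}

\begin{defn}
Let $\ep>0$, $\rho\geq1$ and $R\geq100$. A point $y\in\sR^D$ is \emph{inner} if $y\in Q$ and $\dist(y,\partial Q)>R\rho$. It is \emph{regular} if it is inner, if $z$ oscillates by at most $\ep\rho$ on $S\cap B(y,3\rho)$, and if
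\begin{equation}\label{eq:regular}
\Big|\int_S(\Theta-tP):\Psi\,d\cH\Big|\leq\ep\rho^D
\end{equation}
for every field $\Psi$ of symmetric matrices of trace zero, supported in $B(y,2\rho)$, with $|\Psi|+\rho|\nabla\Psi|\leq1$.
\end{defn}

\begin{lem}\label{lem:regular}
For each $\ep>0$ there exists $\theta\in\,]0,1[$ such that, for all $R\geq100$, $n\geq1$, $\rho\geq1$ and every inner point $y$,
\[\Prb\big(y\text{ is not regular and }h_{R\rho}(y)\leq\theta R\rho\big)\leq Ce^{-c\rho},\]
where $C$ and $c$ also depend on $\ep$ and $R$.
\end{lem}

\begin{lem}\label{lem:collar}
For $R\geq1$ and $\delta>0$ there exist $C,c$, depending also on $R$ and $\delta$, such that for all $n,\ell\geq1$,
\[\E\,\cH\big(\{x\in S:\ell<\dis(x)\leq2\ell,\ \dist(\bar x,\partial Q)\leq R\ell\}\big)\leq\frac\delta\ell\,\E\int_S\Big(\dis-\frac\ell2\Big)_+d\cH+Ce^{-c\ell}n^D.\]
\end{lem}

\begin{proof}[Proof of lemma \ref{lem:regular}]
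It suffices to find $j$ such that the event is disjoint from $\cG_j(y,\rho)$ for all $\rho\geq j$. If there is no such $j$, we apply lemma \ref{lem:blowup} in $B(0,R)$ to a sequence of counterexamples. The limit lies in $\{|z|\leq\theta R\}$. By (G3), the set $S^\infty\cap B(0,4)$ is empty or lies on a graph whose slope goes to $0$ with $\theta$, uniformly in $R$. For small $\theta$, the oscillation bound therefore holds for large $j$.

The trace-free part of $(\Theta-tP)\cH|_{S^j}$ converges weakly to $\nu(e_d\otimes e_d-\nn\otimes\nn)\cH|_{S^\infty}$, whose mass in $B(0,3)$ is less than $\ep/2$ for small $\theta$. The convergence is uniform on the compact family of rescaled fields $\Psi$. So \eqref{eq:regular} also holds for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:collar}]
Let $\cY$ be the union of the balls $B'(\bar x,\ell)$ over the points $x$ of the set to be measured. By lemma \ref{lem:density}, the area of that set is $O(|\cY|)$, and $\cY\subset B'(0,Cn)$. Fix $R'\geq6$. We claim that for some $j=j(R')$, if $\ell\geq j$, $y\in\cY$ and $\cG_j(y,\ell)$ occurs, then
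\begin{equation}\label{eq:mean}
\int_{S\cap B(y,R'\ell)}(\dis-\ell/2)_+\,d\cH\geq c\,\ell\,(R'\ell)^D,
\end{equation}
with $c$ independent of $R'$. Otherwise, rescale a sequence of counterexamples by $\ell$. After extraction, the rescaled functions $\dis$ converge to a convex function $\dis^\infty$, and lemma \ref{lem:blowup} applies in all the balls compactly contained in $\{\dis^\infty>0\}$. The limit $S^\infty$ has a point of norm at most $3$ where $\dis^\infty\geq1$. Then (G4) with $v=(\dis^\infty-1/2)_+$ gives \eqref{eq:mean} for large $j$, which proves the claim.

The set $\cY$ lies within distance $(R+1)\ell$ of $2D$ hyperplanes of $\sR^D$. Hence, for any $x$, the points $y\in\cY$ such that $x\in B(y,R'\ell)$ have measure $O(R\ell(R'\ell)^{D-1})$. We integrate \eqref{eq:mean} in $y$ and choose $R'$ much larger than $R/\delta$.
\end{proof}

\section{Height of the minimal cutset}\label{sect:height}

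In this section we fix $q\geq4$ and we set
\[\Lambda=\max\Big(1,\ \sup_{\ell\geq1}\ \ell^qn^{-D}\,\E\,\cH(S\cap\{\ell<\dis\leq2\ell\})\Big).\]
This number is finite by lemma \ref{lem:density}. Our aim is to bound it uniformly in $n$.

Let $1\leq\ell\leq s$, and take a maximal $\ell$-separated subset of $S\cap\{\dis>\ell\}$. By (G1), it has at most $C\ell^{-D}\cH(S\cap\{\dis>\ell/2\})$ points. The balls of radius $2s$ around their projections cover $\{h_s>\ell\}$. Hence
\begin{equation}\label{eq:cover}
\int\Prb(h_s(y)>\ell)\,dy\lesssim(s/\ell)^D\,\Lambda\,\ell^{-q}\,n^D.
\end{equation}

\subsection{Bending fields}

To a function $\phi$ on $\sR^D$ we associate the field $X_\phi$ and the symmetric part $e_\phi$ of its gradient:
\[X_\phi(\bar x,z)=\Big(-z\nabla\phi(\bar x),\ \phi(\bar x)+\frac{z^2}2\Delta\phi(\bar x)\Big),\qquad
e_\phi=\begin{pmatrix}-z\nabla^2\phi&\frac{z^2}4\nabla\Delta\phi\\[2pt]\frac{z^2}4(\nabla\Delta\phi)^{\mathsf T}&z\Delta\phi\end{pmatrix}.\]
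The field $X_\phi$ is divergence free. It vanishes on $\partial Q$ if $\phi$ does, and $P:e_\phi=-z\Delta\phi$. We set
\[L_s(\phi)=\int_{S\cap\{|z|\leq s\}}\cD_{X_\phi}\,d\cH.\]

\step{Test functions.} Let $g:Q\to[-1,1]$ be a random function, which may depend on $S$, and let $G=\E\|g\|_{L^1(Q)}$. Extend $g$ to $\sR^D$ by odd reflections across the faces of $Q$. Let $\phi$ be the $2n$-periodic solution of $-\Delta\phi=g$ with mean zero. Fix a smooth radial probability density $\eta$, supported in $B'(0,1)$ and positive on $\overline{B'(0,1/2)}$, and put
\[\eta_s=s^{-D}\eta(\cdot/s),\qquad\phi_s=\phi*\eta_s,\qquad w_s(y)=s^{-D}\int_{B'(y,10s)}|\nabla^2\phi|.\]
Each $\phi_s$ is odd across the faces, so it vanishes on $\partial Q$. For $j\geq2$ we have
\begin{equation}\label{eq:deriv}
|\nabla^j\phi_s|+|\nabla^j\phi_{2s}|\leq C_j\,s^{2-j}w_s(y)\quad\text{on }B'(y,5s).
\end{equation}
Let $s\geq8$, $|\bar x-y|\leq s$, $|z|\leq2s$ and $\varphi\in\{\phi_s,\phi_{2s}\}$. By \eqref{eq:DX} and the symmetry of $\Theta$,
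\begin{equation}\label{eq:strain}
\cD_{X_\varphi}=\Theta:e_\varphi+O(Nw_s(y)),\qquad|e_\varphi|\lesssim|z|\,w_s(y),\qquad|\nabla e_\varphi|\lesssim w_s(y).
\end{equation}
We will only use scales $s\leq2C_0n$. The ball $B(y,10s)$ then misses $S$ unless $|y|<30C_0n$, and from now on the integrals in $y$ are restricted to this range. By the Calder\'on--Zygmund inequality on the torus, $\int w_s^{p'}dy\lesssim\|g\|_{L^1(Q)}$ for $1<p'<\infty$. With H\"older's inequality and \eqref{eq:zeta}, we get for any $p>1$ and any events $\mathcal E_y$
\begin{equation}\label{eq:holder}
\E\int\zeta_s(y)\,\ind_{\mathcal E_y}\,w_s(y)\,dy\lesssim\Big(\int\Prb(\mathcal E_y)\,dy+e^{-s}n^D\Big)^{1/p}G^{1-1/p}.
\end{equation}

\begin{prop}[Approximate equilibrium]\label{prop:equil}
For $8\leq\rho\leq n$,
\[\E|L_\rho(\phi_\rho)|\lesssim\rho^{-1/4}\,n^{D/q}\,G^{1-1/q}+\rho^{1-q/2}\,(\Lambda n^DG)^{1/2}.\]
\end{prop}

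We need an estimate at a single scale, which we prove after the proposition. Let $\|\psi\|_{y,s}$ be the norm of $\psi(y+s\,\cdot)$ in the Sobolev space $H_0^{2D+4}(B'(0,1))$.

\begin{lem}\label{lem:onescale}
For $s\geq8$ and $y\in\sR^D$ there is a variable $Z_s(y)$ with $\E Z_s(y)^q\lesssim1$ such that, on the event $\{h_{10s}(y)\leq s\}$,
\[|L_s(\psi)|\leq Z_s(y)\,s^{3D/4-1}\,\|\psi\|_{y,s}\]
for all the functions $\psi$ that are supported in $B'(y,s)$ and vanish on $\partial Q$.
\end{lem}

\begin{proof}[Proof of proposition \ref{prop:equil}]
Let $s$ run over $\rho,2\rho,4\rho,\dots$ up to the first value $s_*\geq C_0n$. Set $\psi_s=\phi_s-\phi_{2s}$ for $s<s_*$, and $\psi_{s_*}=\phi_{s_*}$. Then
\[L_\rho(\phi_\rho)=\sum_{s\leq s_*}L_s(\psi_s)-\sum_{s<s_*}(L_{2s}-L_s)(\phi_{2s}).\]
The bound \eqref{eq:deriv} holds for $\psi_s$ and all $j\geq0$. For $s<s_*$ this is the Poincar\'e inequality, since convolution with $\eta_s-\eta_{2s}$ cancels affine functions. For $s=s_*$ it is the Poincar\'e inequality on the torus.

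Write $\psi_s=\int\psi_{s,y}\,dy$ with $\psi_{s,y}=\eta_s(\cdot-y)\psi_s$. Then $\|\psi_{s,y}\|_{y,s}\lesssim s^{2-D}w_s(y)$. If $h_{10s}(y)\leq s$, we apply lemma \ref{lem:onescale}. Otherwise we use \eqref{eq:DX}, which gives $|L_s(\psi_{s,y})|\lesssim s\,\zeta_s(y)w_s(y)$. The term $(L_{2s}-L_s)(\phi_{2s})$ is an integral over $S\cap\{s<|z|\leq2s\}$, and we bound it with \eqref{eq:strain}. Altogether,
\[|L_\rho(\phi_\rho)|\lesssim\sum_s\int\Big(s^{1-D/4}Z_s(y)+s\,\zeta_s(y)\ind_{h_{10s}(y)>s}\Big)w_s(y)\,dy.\]
Since $D\geq5$, we have $s^{1-D/4}\leq s^{-1/4}$. We apply H\"older's inequality to the first term, and \eqref{eq:holder} with $p=2$ and \eqref{eq:cover} to the second. Both sums over $s$ are geometric.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:onescale}]
Let $\mathcal E=\{h_{10s}(y)\leq s\}$.

\step{Step 1. A fixed function.} Let $\psi$ be deterministic, with $\|\psi(y+s\,\cdot)\|_{C^4}\leq s$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[-1/2,1/2]$ and supported in $]-1,1[$. The field $X=\chi(z/4s)X_\psi$ is supported in $B=B(y,5s)$ and is divergence free on $\{|z|\leq2s\}$. It satisfies $|\nabla^jX|\lesssim s^{1-j}$ for $j\leq2$.

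Let $O=\{|z|<3s/2\}\cup B^c$. Up to decreasing $u_0$, the flow $\pi_u$ has Jacobian $1$ on $O$ for $|u|\leq u_0$. Given an independent copy $\omega'$ of $\omega$, the configuration
\[\omega_u=\pi_u(\omega\cap O)\cup(\omega'\setminus\pi_u(O))\]
is therefore a Poisson process. It coincides with $\omega$ outside $B$, so lemma \ref{lem:conc} gives
\[\|\tau_n(\omega_u)-\tau_n(\omega)\|_{L^q}\lesssim s^{D/2}.\]
The flow fixes $\partial Q$, hence $\pi_u(S)$ is a cutset of $Q$. On the event $\mathcal E$, we have $B(x,2)\subset O$ for every $x\in S$, and $\int_S\cD_X\,d\cH=L_s(\psi)$. By \eqref{eq:deform}, on $\mathcal E$,
\[\tau_n(\omega_u)\leq\tau_n(\omega)+uL_s(\psi)+Cu^2s^D\zeta_s(y).\]
Taking $u=\pm u_0s^{-D/4}$, we obtain $\|\ind_{\mathcal E}L_s(\psi)\|_{L^q}\lesssim s^{3D/4}$.

\step{Step 2. All the functions at once.} Let $(\psi_k)$ be an orthonormal basis, for $\|\cdot\|_{y,s}$, of the closed subspace of the functions that vanish on $\partial Q$. Define
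\[Z_s(y)^2=s^{2-3D/2}\,\ind_{\mathcal E}\sum_kL_s(\psi_k)^2.\]
The stated inequality is then the Cauchy--Schwarz inequality. By step 1 and the embedding $H^{D+4}\subset C^4$,
\[\|Z_s(y)\|_{L^q}^2\lesssim\sum_k\|\psi_k(y+s\,\cdot)\|_{H^{D+4}}^2.\]
This sum is bounded by a constant, because the embedding of $H_0^{2D+4}(B'(0,1))$ in $H^{D+4}(B'(0,1))$ is Hilbert--Schmidt.
\end{proof}

\subsection{Proof of theorem \ref{thm:height}}

\begin{proof}[Proof of theorem \ref{thm:height}]
We choose parameters in the following order: $K\geq16$, then $\ep\leq1/(2K)$, then $\delta\in\,]0,1[$, then $R$, and finally $\ell_0$. None of them depends on $n$. Let $\ell\geq\ell_0$ and
\[\rho=K\ell,\qquad V=\Lambda\,\ell^{-q}\,n^D.\]
Regular points are defined with the parameters $\ep,\rho,R$. We set
\[\cY=\{y\text{ regular}:h_{4\ell}(y)>\ell\},\qquad\cX=\{y\text{ not regular}:h_{3\rho}(y)>\ep\rho\}.\]
If $x\in S$ and $\ell<\dis(x)\leq2\ell$, then $B'(\bar x,\ell)\subset\cY\cup\cX$. By lemma \ref{lem:density} and \eqref{eq:cover},
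\begin{equation}\label{eq:level}
\cH(S\cap\{\ell<\dis\leq2\ell\})\lesssim|\cY|+|\cX|,\qquad\E|\cY|\lesssim V.
\end{equation}

\step{Step 1. We can ensure that $\E|\cX|+e^{-\rho}n^D\leq\delta V$.} By lemma \ref{lem:regular} and \eqref{eq:cover}, the inner points of $\cX$ have mean measure at most
\[C\theta^{-D-q}R^{-q}V+C_{\ep,R}\,e^{-c_{\ep,R}\,\rho}\,n^D.\]
The first term is less than $\delta V/4$ for large $R$.

Let now $y\in\cX$ be not inner. Pick $x\in S\cap B(y,3\rho)$ with $\dis(x)>\ep\rho$. Then $S\cap B(x,\ep\rho/2)$ is contained in
\[S'=\big\{x'\in S:\ \dis(x')>\ep\rho/2,\ \dist(\bar x',\partial Q)\leq2\ep^{-1}(R+4)\,\dis(x')\big\}.\]
By the covering argument of \eqref{eq:cover}, these points $y$ have measure $O(\ep^{-D}\cH(S'))$. We sum lemma \ref{lem:collar} over the levels $2^i\ep\rho/2$, $i\geq0$, with a sufficiently small value of its parameter $\delta$. This bounds their mean measure by $\delta V/4$, plus $n^D$ times a term exponentially small in $\ell$. Since $V\geq\ell^{-q}n^D$, all the exponential terms together are less than $\delta V/2$ when $\ell_0$ is large.

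\step{Step 2. Choice of the test function.} If $\rho>n$, then $\cY$ is empty and \eqref{eq:Y} below is trivial. So we assume $\rho\leq n$. For $y\in\cY$, the set $S\cap B(y,\rho/4)$ contains a point with $|z|>\ell$, and $z$ oscillates by at most $\ell/2$ on $S\cap B(y,3\rho)$. Hence $z$ has a constant sign on the latter set, and $|z|\geq\ell/2$ there. Let $g(y)$ be this sign, and let $g=0$ on $Q\setminus\cY$. Then $G=\E|\cY|\lesssim V$.

Since $P:e_{\phi_\rho}=z\,(g*\eta_\rho)$, the estimate \eqref{eq:strain} gives
\begin{equation}\label{eq:split}
L_\rho(\phi_\rho)=\int g(y)I_1(y)\,dy+\int I_2(y)\,dy+O\Big(\int\zeta_\rho w_\rho\,dy\Big),
\end{equation}
where
\[I_1(y)=\int_{S\cap\{|z|\leq\rho\}}\eta_\rho(\bar x-y)\,t\,z\,d\cH,\qquad I_2(y)=\int_{S\cap\{|z|\leq\rho\}}\eta_\rho(\bar x-y)\,(\Theta-tP):e_{\phi_\rho}\,d\cH.\]
For $y\in\cY$, we have $g(y)I_1(y)\geq c\ell$ by (G1). A point $y\notin Q$ with $g(y)\neq0$ is at distance at least $R\rho$ from $Q$, so it belongs to $\cX$ as soon as $I_1(y)\neq0$. As $|I_1|\lesssim\rho$, we get
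\begin{equation}\label{eq:main}
\E\int gI_1\,dy\geq c\,\ell\,\E|\cY|-CK\delta\,\ell V.
\end{equation}

\step{Step 3. The error terms.} Note that $n^{D/q}V^{1-1/q}=\Lambda^{-1/q}\ell V$. Proposition \ref{prop:equil} and \eqref{eq:holder} with $p=q$ give
\begin{equation}\label{eq:err1}
\E|L_\rho(\phi_\rho)|+\E\int\zeta_\rho w_\rho\,dy\lesssim(\Lambda^{-1/q}+K^{-1})\,\ell V.
\end{equation}
Write $h=h_{3\rho}(y)$. By \eqref{eq:strain}, we always have $|I_2|\lesssim\min(h,\rho)\,\zeta_\rho w_\rho$. If $y$ is regular and $h\leq\rho/2$, we apply \eqref{eq:regular} to a multiple of $\eta_\rho(\bar x-y)\chi(z/\rho)e_{\phi_\rho}$, where $\chi$ is the cutoff used above. This gives $|I_2|\lesssim\ep\rho\,w_\rho$. In all cases,
\[|I_2(y)|\lesssim\big(\min(h,\ep\rho)+\rho\,\ind_{h>\rho/2}+\rho\,\ind_{y\in\cX}\big)\,\zeta_\rho(y)\,w_\rho(y).\]
By \eqref{eq:holder} with $p=2$, \eqref{eq:cover} and step 1, the last two terms contribute $O((K^{-1}+K\delta^{1/2})\ell V)$ to $\E\int|I_2|$.

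For the first term we use $\min(h,\ep\rho)\leq1+\sum_aa\,\ind_{h>a}$, where $a$ runs over the powers of $2$ in $[1,\ep\rho]$. By \eqref{eq:cover}, $\int\Prb(h>a)\,dy\lesssim(\rho/a)^{D+q}V$. By \eqref{eq:holder} with $p=2(D+q)$, the sum over $a$ contributes at most
\[C\sum_aa\,(\rho/a)^{1/2}V\lesssim K\ep^{1/2}\,\ell V.\]
Together with \eqref{eq:split}, \eqref{eq:main} and \eqref{eq:err1}, this yields
\begin{equation}\label{eq:Y}
\E|\cY|\leq C\big(\Lambda^{-1/q}+K^{-1}+K\ep^{1/2}+K\delta^{1/2}\big)V,
\end{equation}
where $C$ does not depend on $K,\ep,\delta,R$.

\step{Conclusion.} Take $K$ large, and then $\ep$ and $\delta$ small. By \eqref{eq:level} and \eqref{eq:Y}, for all $\ell\geq\ell_0$,
\[\ell^qn^{-D}\,\E\,\cH(S\cap\{\ell<\dis\leq2\ell\})\leq\Lambda/2+C\Lambda^{1-1/q}.\]
For $\ell<\ell_0$, the left hand side is at most $M\ell_0^q$. Hence $\Lambda$ is bounded uniformly in $n$. Since $q\geq4$ is arbitrary, the theorem follows.
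\end{proof}

We record two consequences. Let
\[\fc(y)=\int_{B'(y,2)\times\sR}(1+z^2)\,d\mu.\]
We have $\mu(\{s<\dis\leq2s\})\lesssim\int\zeta_s\ind_{h_{10s}>s}\,dy$ and $\fc\lesssim\zeta_1+\sum_ss^{D+2}\zeta_s\ind_{h_{10s}>s}$, where the sum is over the powers of $2$. By \eqref{eq:zeta} and \eqref{eq:cover} with $q$ large, we get for all $p,r\geq1$
\begin{equation}\label{eq:moments}
\E\,\mu(\{\dis>r\})\lesssim r^{-p}n^D,\qquad\E\int\fc(y)^p\,dy\lesssim n^D.
\end{equation}
Moreover $H_{A_n}(y)\lesssim1+\fc(y)$, by (G1) and because $U_n$ is bounded.

\section{The infinite minimal surface}\label{sect:surface}
\subsection{Stationary minimal surfaces are ordered}

\begin{prop}\label{prop:order}
Let $(\omega,A)$ and $(\omega,A')$ be minimal stationary pairs, coupled so that $(\omega,A,A')$ is stationary. Almost surely, $m(A)\leq m(A')$ implies $A\subset A'$.
\end{prop}

\begin{proof}
For a stationary pair $(\omega,B)$, let $\fe(B)=\E\,T(\partial^*B\cap([0,1[^D\times\sR))$ be the mean capacity per unit area.

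\step{Step 1. The set $A\cap A'$ is minimal.} Let $B$ be jointly stationary with $(\omega,A)$ and have integrable height. Replacing $A$ by $B$ above $Q_r$ is a compact modification, and its lateral cost has mean $O(r^{D-1})$. Hence
\begin{equation}\label{eq:density}
\fe(A)\leq\fe(B).
\end{equation}
The same holds for $A'$. It also holds if $B$ is only stationary under a lattice, with $\fe(B)$ averaged over a period. In particular $\fe(A)=\fe(A')\leq M$. By submodularity of the perimeter, $\fe(A\cap A')+\fe(A\cup A')\leq\fe(A)+\fe(A')$. Thus $\fe(A\cap A')=\fe(A)$.

Suppose that, with positive probability, $A\cap A'$ can be improved inside $B(0,r)$. We replace it by a minimizer with the same exterior values in each of the balls $\overline{B(y,r)}$, $y\in3r\mathbb Z^D$. This strictly lowers $\fe$, which contradicts \eqref{eq:density}.

\step{Step 2. The boundaries are connected.} The set $\bigcup_yB'(y,1)\times\,]-\infty,-H_A(y)[$ is connected and contained in the open set $A$. Let $A^0$ be the component of $A$ that contains it. This is a stationary set of height at most $H_A$, and $\partial A^0\subset\partial A$. Any other component has positive perimeter. Near a regular point of its boundary, $A$ is connected, so such a point is not on $\partial A^0$. If $A\neq A^0$ with positive probability, we thus get $\fe(A^0)<\fe(A)$, which is impossible.

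So $A$ is connected, and in the same way $\sR^d\setminus\overline A$ is connected. Their closures cover $\sR^d$ and intersect along $\partial A$. As $\sR^d$ is unicoherent, $\partial A$ is connected. The argument applies to $A'$ and $A\cap A'$ as well.

\step{Conclusion.} The boundary of $A\cap A'$ is nonempty and contained in $\partial A\cup\partial A'$. By (G5), it is equal to $\partial A$ or to $\partial A'$. Hence $A\subset A'$ or $A'\subset A$. On the invariant event $\{A'\subset A,\ m(A)\leq m(A')\}$, the set $A\setminus A'$ has zero volume per unit area, so it is negligible by the ergodic theorem.
\end{proof}

\subsection{Proof of theorem \ref{thm:surface}}

\begin{proof}[Proof of theorem \ref{thm:surface}]
\step{Step 1. Local limits.} Let $Y_n$ be uniform on $Q_n$ and independent of $\omega$. By lemma \ref{lem:density}, the laws of $(\omega-Y_n,A_n-Y_n)$ are tight for the product of the vague and $L^1_{loc}$ topologies. Any limit point $(\omega,A)$ is stationary, and it is minimal by (G2). The height is lower semi-continuous, so by \eqref{eq:moments} all the moments of $H_A(0)$ are finite. By Fatou's lemma, the same is true of the variable $\fc(0)$ computed on $\partial A$.

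\step{Step 2. Classification.} Let $(\omega,A)$ be any minimal stationary pair, and let $m=m(A)$. This variable is invariant under horizontal translations, and $\omega$ is ergodic for them. So $m$ is independent of $\omega$. Therefore $(\omega-me_d,A-me_d)$ is a minimal stationary pair of mean height $0$.

Take two pairs of mean height $0$ and couple them independently given $\omega$. This coupling is stationary, so the two sets coincide by proposition \ref{prop:order}. There is thus exactly one such law, and under it the set is a function $\cA(\omega)$ of the environment. This proves (i) and (ii). We fix a version of $\cA$ that commutes with the horizontal translations. By uniqueness, the law of $(\omega,\partial\cA)$ is invariant under the reflection $z\mapsto-z$.

\step{Step 3. The bending moment.} If $\phi$ is affine, $X_\phi$ is an infinitesimal rigid motion and $\cD_{X_\phi}=0$. We can therefore define a symmetric $D\times D$ matrix $\fB(x)$ by
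\[\fB(x):\nabla^2\phi=\cD_{X_\phi}(x)\qquad\text{for all polynomials $\phi$ of degree at most $2$.}\]
We have $|\fB|\lesssim N(1+|z|)$. For a surface $S$ we set $b_\rho(y)=\int_S\eta_\rho(\bar x-y)\,\fB(x)\,d\cH(x)$. We claim that for a limit point $(\omega,A)$ of step 1,
\begin{equation}\label{eq:moment}
b_\rho(0)\longrightarrow-\nu\,m(A)\,I\qquad\text{in $L^2$ as $\rho\to\infty$.}
\end{equation}
Consider first $\partial\cA$. By the mean ergodic theorem, the averages of $t$, $\Theta$ and $\fB$ against $\eta_\rho(\bar x)\,d\cH$ converge in $L^2$ to constants $\fe(\cA)$, $\overline\Theta$ and $\overline\fB$. The reflection $z\mapsto-z$ transforms $X_\phi$ into $X_{-\phi}$, so $\overline\fB=0$. By (i) and the Borel--Cantelli lemma, $\sup_{|y|\leq r}H_\cA(y)=o(r)$ almost surely. We apply lemma \ref{lem:blowup} to $\partial\cA$, along a sequence such that $\Prb(\cG_j(0,\rho_j)^c)\leq2^{-j}$. The limit is the hyperplane $\{z=0\}$, and we obtain
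\begin{equation}\label{eq:meanstress}
\fe(\cA)=\nu,\qquad\overline\Theta:E=\nu\,P:E\quad\text{for symmetric $E$ of trace zero.}
\end{equation}
Now $(\omega,A)$ is the translate by $me_d$ of a copy of $(\omega,\cA)$ independent of $m$. For quadratic $\phi$, the field $X_\phi(\cdot+me_d)-X_\phi$ is affine. Its gradient is $mE$, where $E$ is the block diagonal matrix with blocks $-\nabla^2\phi$ and $\Delta\phi$. The translation thus adds $m\,\Theta:E$ to $\fB:\nabla^2\phi$. Since $\overline\Theta:E=-\nu\Delta\phi$, this proves \eqref{eq:moment}.

\step{Step 4. The limit points have mean height zero.} We return to $S_n$ and fix $\rho\geq8$. Write $b_\rho=\beta_\rho I+b_\rho^\circ$ with $\tr b_\rho^\circ=0$. Take $g=-\operatorname{sign}\beta_\rho$ on $Q$, and let $\phi$ be the associated test function. We compare $\phi_\rho$ with its Taylor polynomial of degree $2$ at $\bar x$. By \eqref{eq:DX} and \eqref{eq:deriv}, for $|y-\bar x|\leq2$,
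\[\big|\ind_{|z|\leq\rho}\,\cD_{X_{\phi_\rho}}(x)-\fB(x):\nabla^2\phi_\rho(\bar x)\big|\lesssim\rho^{-1}N(x)(1+z^2)\,w_\rho(y).\]
Hence $L_\rho(\phi_\rho)$ differs from $\int b_\rho:\nabla^2\phi\,dy$ by $O(\rho^{-1}\int\fc\,w_\rho\,dy)$. Since $\Lambda$ is bounded and $G\leq n^D$, proposition \ref{prop:equil} and \eqref{eq:moments} give
\[\E\Big|\int b_\rho:\nabla^2\phi\,dy\Big|\lesssim\rho^{-1/4}n^D.\]
On $Q$ we have $\beta_\rho\Delta\phi=|\beta_\rho|$. Moreover $\int|\nabla^2\phi|^2dy\lesssim n^D$. Therefore
\[\E|\beta_\rho(Y_n)|\lesssim\rho^{-1/4}+\Big(\E|b_\rho^\circ(Y_n)|^2+n^{-D}\,\E\int_{\sR^D\setminus Q}|b_\rho|^2\,dy\Big)^{1/2}.\]
By \eqref{eq:moments}, $\E\int|b_\rho|^4dy\lesssim n^D$. By theorem \ref{thm:height} and (G1), the set $\{y\notin Q:b_\rho(y)\neq0\}$ has mean measure $o(n^D)$. So the last term in the parenthesis goes to $0$.

Along a subsequence that converges to $(\omega,A)$, the matrix $b_\rho(Y_n)$ converges in law by (G2), the contribution of large $|z|$ being uniformly small by \eqref{eq:moments}. Its fourth moment is bounded. In the limit we get
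\[\E|\beta_\rho(0)|\lesssim\rho^{-1/4}+\big(\E|b_\rho^\circ(0)|^2\big)^{1/2}.\]
We let $\rho\to\infty$ and use \eqref{eq:moment}. This gives $\nu\,\E|m(A)|=0$, so $A=\cA(\omega)$.

\step{Conclusion.} In any limit point of the triple below, both sets are equal to $\cA(\omega)$. Hence
\begin{equation}\label{eq:triple}
(\omega-Y_n,\ A_n-Y_n,\ \cA(\omega)-Y_n)\longrightarrow(\omega,\cA(\omega),\cA(\omega))\quad\text{in law.}
\end{equation}
The heights being uniformly integrable, (iii) follows.
\end{proof}

\section{Central limit theorem and upper large deviations}\label{sect:clt}

Let $\Gamma_n(p)=\tau_n(\omega\cup\{p\})-\tau_n(\omega)$ be the cost of adding the point $p=(\bar p,z)$. We call a field $\Gamma(p,\omega)$ \emph{local} if it is bounded and if, for some $r$, it vanishes for $|z|>r$ and is a function of $z$ and of $(\omega-\bar p)\cap B(0,r)$.

\begin{prop}\label{prop:local}
For each $\ep>0$ there exists a local field $\Gamma^\ep$ such that
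\[\limsup_{n\to\infty}\ \lambda\,n^{-D}\int_{\sR^d}\E\big|\Gamma_n(p)-\ind_{Q_n}(\bar p)\,\Gamma^\ep(p)\big|^2dp\leq\ep^2.\]
\end{prop}

\begin{proof}
\step{Step 1. Distant points.} By lemma \ref{lem:density}, $|\Gamma_n|\leq C_1$ for a constant $C_1$. Moreover $\Gamma_n(p)=0$ unless $S_n(\omega)$ or $S_n(\omega\cup\{p\})$ meets $B(p,1)$. By (P2), (G1) and \eqref{eq:moments}, for $r\geq4$,
\begin{equation}\label{eq:far}
\int_{\{\dis(p)>r\}}\E|\Gamma_n(p)|\,dp\lesssim\E\,\mu(\{\dis>r-2\})\lesssim r^{-2}n^D.
\end{equation}

\step{Step 2. Moving a point vertically.} For $p\in\omega$, set
\[k_n(p,\omega)=\int_{S_n(\omega)}f_p\cdot e_d\,d\cH,\qquad k(p,\omega)=\int_{\partial\cA(\omega)}f_p\cdot e_d\,d\cH.\]
Both are $O(N(p))$. By (P2), \eqref{eq:triple} and (G2), for fixed $r$,
\begin{equation}\label{eq:force}
\lambda\int_{Q_n\times[-r,r+1]}\E|k_n-k|(p,\omega\cup\{p\})\,dp=\E\sum_{p\in\omega\cap(Q_n\times[-r,r+1])}|k_n-k|(p,\omega)=o(n^D).
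\end{equation}
The function $z\mapsto\Gamma_n(\bar p,z)$ is locally Lipschitz. At each point it is touched from above by the smooth function obtained by freezing the minimizer. Its derivative is therefore $k_n(p,\omega\cup\{p\})$ almost everywhere. Writing $p'=(\bar p,z')$, we get for $|z|\leq r$
\[\Gamma_n(\bar p,z)=\int_r^{r+1}\Gamma_n(\bar p,r')\,dr'-\int_r^{r+1}\!\!\int_z^{r'}k_n(p',\omega\cup\{p'\})\,dz'\,dr'.\]
Define $\widetilde\Gamma^r(p)$ by keeping only the last term, with its sign, replacing $k_n$ by $k$, and truncating the result to $[-C_1,C_1]$. Set $\widetilde\Gamma^r(p)=0$ for $|z|>r$. The region $\{\bar p\notin Q_n,\ \dis(p)\leq r\}$ has volume $o(n^D)$. So \eqref{eq:far} and \eqref{eq:force} give
\[\limsup_{n\to\infty}\ n^{-D}\int\E\big|\Gamma_n(p)-\ind_{Q_n}(\bar p)\widetilde\Gamma^r(p)\big|\,dp\lesssim1/r.\]
Both fields are bounded by $C_1$, so the same estimate holds for the square. We fix $r$ large. The field $\widetilde\Gamma^r$ is a function of $z$ and $\omega-\bar p$. We take for $\Gamma^\ep(p)$ its conditional expectation given $\omega\cap B(\bar p,r_1)$. By martingale convergence, this field is suitable for large $r_1$.
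\end{proof}

\begin{proof}[Proof of theorem \ref{thm:clt}]
Let $W_n^\ep=\mathcal I(\ind_{Q_n}\Gamma^\ep)$. By (P3) and proposition \ref{prop:local},
\[\limsup_{n\to\infty}\ n^{-D/2}\,\|\tau_n-\E\tau_n-W_n^\ep\|_{L^2}\leq\ep.\]
Split $Q_n$ into $n^D$ unit cubes. Since $\Gamma^\ep$ is local, this writes $W_n^\ep$ as a sum of centered square integrable variables, which form a stationary field with a finite range of dependence. They are orthogonal, with a common variance $\sigma_\ep^2$. By the central limit theorem for such fields, $W_n^\ep/n^{D/2}$ converges in law to $\mathcal N(0,\sigma_\ep^2)$. We have $|\sigma_\ep-\sigma_{\ep'}|\leq\ep+\ep'$, so $\sigma_\ep$ has a limit $\sigma$ as $\ep\to0$. Both convergences of the theorem follow.

Assume now hypothesis \ref{hypo:mono}. Let $t^p$ be the capacity in the environment $\omega\cup\{p\}$. Using $S_n(\omega)$ as a competitor, we get $-\Gamma_n(p)\geq\int_{S_n}(t-t^p)\,d\cH\geq0$. By \eqref{eq:triple}, (G2) and Fatou's lemma,
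\[\liminf_{n\to\infty}\ n^{-D}\int_{Q_n\times[-r,r]}-\E\Gamma_n(p)\,dp\geq\E\int_{\partial\cA\cap(]0,1[^D\times\{|z|<r-1\})}\int_{\sR^d}(t-t^p)\,dp\,d\cH.\]
The right hand side is positive for large $r$. The Cauchy--Schwarz inequality and the lower bound in \eqref{eq:ito} give $\sigma>0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:uld}]
In this proof all the boundaries are restricted to $]0,n[^D\times\sR$. Consider families $(B_1,\dots,B_n)$ of sets with $\sH\subset B_j\subset\{z<n\}$. For a unit lattice cube $K$, let $K^+$ be its open $1$-neighborhood and let $a_K=\sum_j\cH(\partial^*B_j\cap K^+)$. We define
\[\Psi_n=\min\Big\{\sum_{j=1}^nT(\partial^*B_j):\ \sum_Ka_K^2\leq C_2n^d\Big\}.\]
For large $C_2$ the half-spaces $\{z<j\}$ satisfy the constraint, and the minimum is attained by lower semi-continuity. Clearly $\Psi_n\geq n\Phi_n$. The constraint does not depend on $\omega$, so (P1) applies to $\Psi_n$ with $\alpha_K=Ma_K$ and $v=M^2C_2n^d$. It remains to prove that the median of $\Psi_n$ is at most $(\nu+o(1))n^d$.

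We take $B_j=(\cA_j\cup\sH)\cap\{z<n\}$. By the ergodic theorem and \eqref{eq:meanstress}, $n^{-d}\sum_jT(\partial\cA_j)$ converges to $\nu$ in $L^1$. The truncations add a capacity whose mean is at most
\[Cn^D\sum_j\Prb\big(H_\cA(0)\geq\min(j,n-j)\big)=O(n^D).\]
Let $z_K$ be the height of the center of $K$, and let $J_K$ be the set of the indices $j$ such that $\partial^*B_j$ meets $K^+$. By (G1),
\[a_K^2\lesssim(\card J_K)^2\lesssim\sum_{j\in J_K}(1+|j-z_K|).\]
Moreover $\Prb(j\in J_K)\lesssim\Prb(H_\cA(0)\geq|j-z_K|-C)$. By theorem \ref{thm:surface}(i), $\E a_K^2$ is therefore bounded. Only $O(n^d)$ cubes contribute, so for large $C_2$ our family satisfies the constraint with probability at least $3/4$. This gives the bound on the median and ends the proof.
\end{proof}

\end{document}
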